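\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\NN}{\mathbb N}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Sums of five cube-full numbers]{On a problem of Erd\H os and Ivi\'c:\\ sums of five cube-full numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
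We prove unconditionally that every sufficiently large integer is the sum of five cube-full numbers.
\end{abstract}
\maketitle

\section{Introduction}
A natural number is \emph{$r$-full} when each prime that divides it does so at least $r$ times. There are $\asymp x^{1/r}$ such numbers up to $x$, so they outnumber the $r$-th powers only by a constant factor. Erd\H os and Ivi\'c asked whether every large integer is a sum of at most $r+1$ of them (see \cite[Problem 1107]{Bloom}). Heath-Brown \cite{HB} proved this for $r=2$ by means of ternary quadratic forms. We are concerned with $r=3$. Even with square-root cancellation in the relevant exponential sums, the usual treatment of the minor arcs in the Hardy--Littlewood method would here require more than six summands. We show that five are enough.

\begin{theorem}\label{t1}
Every sufficiently large natural number is the sum of five cube-full natural numbers.
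\end{theorem}

The best bound that we know of in the literature is seven, which follows from Linnik's theorem \cite{Lin43} on sums of cubes (see also Watson \cite{Wat}). Browning and Yamagishi \cite{BY} treat $r$-full numbers by the circle method, with more summands. Davenport \cite{Dav} showed that almost all integers are sums of four positive cubes. In the other direction, Beyer de Ryke \cite{BdR} has recently shown that a positive proportion of the integers are not sums of at most three cube-full numbers. The order of the cube-full numbers as an asymptotic basis is therefore four or five. We do not decide between these values, so Theorem \ref{t1} stops one summand short of what Erd\H os and Ivi\'c asked for.

The summands that we construct are close to being cubes. Theorem \ref{t1} is an immediate consequence of the following more precise statement.

\begin{theorem}\label{t2}
There is an absolute constant $A$ with the following property. For every sufficiently large $n$ there exists $c\in\{1,5^4,5^5\}$ such that the equation
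\begin{equation}\label{1.1}
n=x_1^3+x_2^3+\sigma x_3^3+\sigma x_4^3+cx_5^3
\end{equation}
has at least $n^{8/25}$ solutions in natural numbers $\sigma,x_1,\ldots,x_5$, with $\sigma\le(\log n)^A$ and $\sigma\mid(x_3,x_4)$.
\end{theorem}

Linnik groups six cubes into three pairs, each with a prescribed sum, and so obtains a ternary quadratic form. He uses the remaining cube to remove a large common factor from its coefficients. Golubeva \cite{Gol} lowers the level in this way and also forces a square factor into the number to be represented; her method is developed further by Wooley \cite{Woo}. We need all of these devices. With five summands, however, there are only two pairs, and the resulting form is binary. Such binary forms also occur, within a mean square estimate, in the work of Ding, Li, Liu, Sun and Zhao \cite{DLLSZ} on eight cubes of primes.

A single binary form represents almost no integers. In \S2 we therefore use the freedom in the coefficient $\sigma$ to produce many binary forms, any one of which may be used to represent one and the same integer $M$. We show that one of them succeeds when $M$ has few prime factors and no divisor in a certain sparse set. In \S3 we construct many values of $M$ with few prime factors, and in \S4 we show that most of these have no divisor in the sparse set. We use Siegel's theorem, so the lower bound required of $n$ is ineffective.

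Throughout, $n$ is large and $L=\log n$. The letters $p$, $\ell$, $\alpha$ and $\varpi$ denote primes, and $\omega(d)$ is the number of distinct prime divisors of $d$. Implied constants are absolute unless otherwise indicated.

\section{Binary quadratic forms: preliminaries}
Suppose that $\alpha^3+\sigma=K$, and put
\begin{equation}\label{2.1}
x_1=\tfrac12(q\alpha+y),\quad x_2=\tfrac12(q\alpha-y),\quad x_3=\tfrac12(q+z),\quad x_4=\tfrac12(q-z).
\end{equation}
Then
\begin{equation}\label{2.2}
x_1^3+x_2^3+\sigma x_3^3+\sigma x_4^3=\tfrac14Kq^3+\tfrac34q(\alpha y^2+\sigma z^2).
\end{equation}
Once $K$, $q$ and the fifth summand in \eqref{1.1} have been chosen, the value required of $\alpha y^2+\sigma z^2$ is fixed. We are still free to choose the decomposition $K=\alpha^3+\sigma$, and may do so after inspecting the prime factors of that value. To keep the summands cube-full, we draw the primes dividing $\sigma$ from a small set fixed in advance, and arrange that all of them divide $q$ and $z$.

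One of our parameters depends on the fundamental lemma of sieve theory \cite[Lemma 6.3]{IK}, which we use in the following form.

\begin{lemma}\label{sieve}
There is an absolute constant $s\ge1$ with the following property. Let $Z\ge7$, let $\Pi$ be a product of distinct primes in $[7,Z]$, and let $g$ be multiplicative with $0\le g(p)\le3/p$ for $p\mid\Pi$. Let $V>0$, and suppose that a finite sequence of integers has $g(d)V+r_d$ members divisible by $d$, for each $d\mid\Pi$. Then the number of its members coprime to $\Pi$ is at least
\[
\tfrac12V\prod_{p\mid\Pi}(1-g(p))-\sum_{d\mid\Pi,\ d\le Z^s}|r_d|.
\]
\end{lemma}

Put $\eta=10^{-4}$ and $\delta=\eta/7$, and fix a multiple $u$ of $6$ with $u\ge3\cdot10^6s/\eta$. Write
\[
\kappa=(8+2^u)^{-1}\quad\text{and}\quad H=L^{(1+\delta)u/3},
\]
so that
\begin{equation}\label{2.3}
H^\eta\ge L^{10^6s}.
\end{equation}
Since $\omega(n)\le L$, the prime number theorem in arithmetic progressions supplies a set $\cS$ of $\lfloor L^{1-\delta}\rfloor$ primes $\ell$ with
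\[
L^{1+\delta}<\ell\le2L^{1+\delta},\quad \ell\equiv-1\pmod{120}\quad\text{and}\quad \ell\nmid n.
\]
We denote their product by $\rho$. The integer $K$ is found by a box principle of the kind applied to $S$-unit equations by Erd\H os, Stewart and Tijdeman \cite{EST}.

\begin{lemma}\label{family}
There exist $K\in\NN$, a sign $\vartheta\in\{\pm1\}$, and a set $\cA$ of at least $H^{1-\eta}$ primes $\alpha\in(H,2H]$, all congruent to $-1$ modulo $120$, with the following property. For each $\alpha\in\cA$, the number $\sigma_\alpha=K-\alpha^3$ is a product of $u$ distinct primes $\ell\in\cS$, each satisfying $\leg{\alpha}{\ell}=\vartheta$.
\end{lemma}

\begin{proof}
There are $\gg H/\log H$ primes $\alpha\equiv-1\pmod{120}$ in $(H,2H]$, and none lies in $\cS$. For each of them, the symbol $\leg{\alpha}{\ell}$ takes the same value for at least half of the primes $\ell\in\cS$. Choose a sign $\vartheta$ which serves for at least half of the $\alpha$. Each such $\alpha$ yields $\gg L^{(1-\delta)u}$ products $\sigma$ of the required kind. These satisfy $H^3<\sigma\le2^uH^3$, so that $\alpha^3+\sigma\le\kappa^{-1}L^{(1+\delta)u}$. Some value $K$ of $\alpha^3+\sigma$ therefore arises from
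\[
\gg HL^{-2\delta u}(\log H)^{-1}\ge H^{1-6\delta}(\log H)^{-1}
\]
pairs $(\alpha,\sigma)$. These pairs have distinct $\alpha$, and $6\delta<\eta$.
\end{proof}

We fix $K$, $\vartheta$ and $\cA$, and write $J=|\cA|$. As $u$ is even, one has $\sigma_\alpha\equiv1\pmod{120}$. Hence $120\mid K$, and $D_\alpha=-\alpha\sigma_\alpha$ is squarefree with $D_\alpha\equiv1\pmod{120}$. Thus $D_\alpha$ is the discriminant of $F_\alpha=\QQ(\sqrt{D_\alpha})$, and $2$, $3$ and $5$ split in this field. The numbers $K$ and $|D_\alpha|$ are at most $L^{O(1)}$, and
\begin{equation}\label{2.4}
\min\{\alpha^3,\sigma_\alpha\}>H^3\ge\kappa K.
\end{equation}

We call a squarefree integer $d>1$ with $(d,30)=1$ \emph{exceptional} when
\[
\Bigl|\sum_{\alpha\in\cA}\leg{D_\alpha}{d}\Bigr|>JH^{-\eta}.
\]
As in Linnik's treatment \cite{Lin42} of the least quadratic non-residue, the large sieve shows that such integers are rare.

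\begin{lemma}\label{rare}
When $\exp(L^{1-\delta/2})\le Y\le n$, there are at most $Y^{9\eta}$ exceptional integers $d\le Y$.
\end{lemma}

\begin{proof}
Sort the integers $d$ according to the values of $\leg{-1}{d}$ and $\leg{\ell}{d}$ $(\ell\in\cS)$. There are at most $3^{|\cS|+1}=Y^{o(1)}$ classes. Within one class we have $\leg{D_\alpha}{d}=b_\alpha\chi_d(\alpha)$, where $b_\alpha\in\{0,\pm1\}$ is independent of $d$, and $\chi_d=\leg{\cdot}{d}$ is a primitive character modulo $d$.

Let $k$ be the least integer with $(2H)^k\ge Y^2$. Then $k\le L$, so that $2k\le H^\eta$ by \eqref{2.3}. On expanding the $k$-th power we have
\[
\Bigl(\sum_{\alpha\in\cA}b_\alpha\chi_d(\alpha)\Bigr)^k=\sum_{m\le(2H)^k}a_m\chi_d(m),
\]
where the $a_m$ are independent of $d$, and $\sum|a_m|^2\le k!\,J^k$ by unique factorisation. The large sieve inequality \cite[Theorem 7.13]{IK} states that
\[
\sum_{d\le Y}\ \sideset{}{^*}\sum_{\chi\bmod d}\Bigl|\sum_{m\le N}a_m\chi(m)\Bigr|^2\le(Y^2+N)\sum_{m\le N}|a_m|^2,
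\]
the inner sum being over primitive characters. The number of exceptional $d\le Y$ in our class is consequently at most
\[
\frac{2(2kHJ)^k}{(JH^{-\eta})^{2k}}\le2(2kH^{3\eta})^k\le2H^{4\eta k}\le2(2HY^2)^{4\eta}=Y^{8\eta+o(1)}.
\]
The lemma follows on summing over the classes.
\end{proof}

We say that an even natural number $M$ is \emph{good} when it satisfies the following conditions:
\begin{itemize}
\item[(a)] one has $\leg{M}{\ell}=\vartheta$ for every $\ell\in\cS$;
\item[(b)] the product $M^*$ of the distinct primes $p>5$ dividing $M$ has no prime factor $p\le2H$, and $2^{\omega(M^*)}\le H^\eta$;
\item[(c)] no divisor of $M$ is exceptional.
\end{itemize}

\begin{lemma}\label{rational}
Let $M$ be good. Then there exists $\alpha\in\cA$ such that every prime divisor of $M$ splits in $F_\alpha$, and the equation $\alpha y^2+\sigma_\alpha z^2=M$ has a rational solution.
\end{lemma}

\begin{proof}
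By (a) and (b), the integer $M$ is coprime to every $D_\alpha$. By (b) and (c),
\[
\sum_{\alpha\in\cA}\prod_{p\mid M^*}\left(1+\leg{D_\alpha}{p}\right)=\sum_{d\mid M^*}\sum_{\alpha\in\cA}\leg{D_\alpha}{d}\ge J-(2^{\omega(M^*)}-1)JH^{-\eta}>0.
\]
Hence there is an $\alpha\in\cA$ for which every prime dividing $30M$ splits in $F_\alpha$.

Consider the ternary form $\alpha y^2+\sigma_\alpha z^2-Mx^2$, which is isotropic over $\mathbb R$. When $p\mid30M$ it is isotropic over $\QQ_p$, since $-\alpha\sigma_\alpha$ is a square there. When $p\mid\sigma_\alpha$ it is isotropic over $\QQ_p$, since $\leg{\alpha M}{p}=\vartheta^2=1$. When $p\nmid30MD_\alpha$ it is isotropic over $\QQ_p$, since $p$ is odd and the coefficients are units. Hilbert reciprocity shows that it is isotropic at the one remaining place $\alpha$. By the Hasse--Minkowski theorem it has a non-trivial rational zero, and in such a zero $x\ne0$.
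\end{proof}

To pass to an integral solution we must deal with the class group of $F_\alpha$. An integer with sufficiently many well-distributed prime factors is represented by every form in its genus, a principle used by Blomer \cite{Blo}, Bourgain and Fuchs \cite{BF}, and Green and Soundararajan \cite{GS}. We need one small multiplier that works for all $\alpha$, and we find it by the random method of Erd\H os and R\'enyi \cite{ER}.

\begin{lemma}\label{multiplier}
There exists $Q\in\NN$ with $\log Q\le L^{1/2}$, composed of primes $p\equiv2\pmod3$ with $p\nmid10n$, such that for each $\alpha\in\cA$, every ideal class of $F_\alpha$ contains an integral ideal whose norm divides $Q$.
\end{lemma}

\begin{proof}
Let $\chi_3$ be the non-principal character modulo $3$. We use the Siegel--Walfisz theorem for imaginary quadratic fields (see \cite{Golds} or \cite[\S5.10]{IK}) in the following form. Suppose that the field has discriminant $D$ with $|D|\le(\log x)^B$, that $\psi$ is a character of its class group, and that $\chi$ is $\psi$ or $\psi\cdot(\chi_3\circ\Nm)$. Then
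\[
\sum_{\Nm\fp\le x}\chi(\fp)=E(\chi)\,\mathrm{li}(x)+O_B\bigl(x(\log x)^{-2}\bigr),
\]
where $E(\chi)$ is $1$ when $\chi$ is trivial and $0$ otherwise. (When such a $\chi$ is real, its $L$-function is a product of two Dirichlet $L$-functions, so Siegel's theorem applies.) In $F_\alpha$ the character $\psi\cdot(\chi_3\circ\Nm)$ is never trivial, since it takes the value $-1$ on the principal ideal $(\sqrt{D_\alpha})$.

Take $x=\exp(L^{1/3})$, and let $\cP$ be the set of primes $p\in(x,2x]$ with $p\equiv2\pmod3$ and $p\nmid n$. None of these ramifies in any $F_\alpha$. On detecting the congruence by $\frac12(1-\chi_3(p))$, we find that uniformly in $\alpha$ and $\psi$,
\begin{equation}\label{2.5}
\sum_{p\in\cP}\ \sum_{\Nm\fp=p}\psi(\fp)=(E(\psi)+o(1))|\cP|.
\end{equation}

Put $v=\lfloor L^{1/10}\rfloor$, and choose $p_1,\ldots,p_v$ independently and uniformly from $\cP$. If $p_i$ splits in $F_\alpha$, let $\fp_{i,\alpha}$ be one of the two primes above it, chosen by an independent toss of a fair coin. Otherwise let $\fp_{i,\alpha}$ be the unit ideal. By \eqref{2.5}, the latter case has probability $\frac12+o(1)$, and for non-trivial $\psi$ the expectation of $\psi(\fp_{i,\alpha})$ is $\frac12+o(1)$. Thus $\frac14|1+\psi(\fp_{i,\alpha})|^2$ has expectation $\frac34+o(1)$, and so $\frac12|1+\psi(\fp_{i,\alpha})|$ has expectation at most $\frac9{10}$. There are $L^{O(1)}$ pairs $(\alpha,\psi)$. Hence
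\[
\sum_{\alpha\in\cA}\ \sum_{\psi\ne1}\ \prod_{i=1}^v\tfrac12|1+\psi(\fp_{i,\alpha})|
\]
has expectation at most $L^{O(1)}(9/10)^v<1$. Fix a choice for which this sum is less than $1$.

Let $C$ be an ideal class of $F_\alpha$, and let $h$ be the class number. The number of subsets of $\{1,\ldots,v\}$ over which the product of the $\fp_{i,\alpha}$ lies in $C$ is
\[
\frac1h\sum_\psi\overline{\psi(C)}\prod_{i=1}^v(1+\psi(\fp_{i,\alpha})).
\]
This is positive, because the trivial character contributes more than all the others together. We may therefore take $Q=p_1\cdots p_v$.
\end{proof}

Write $\Theta=\rho Q$. Then $(\Theta,30n)=1$, every prime factor of $\Theta$ is congruent to $2$ modulo $3$, and
\begin{equation}\label{2.6}
\log\Theta\ll L^{1-\delta}\log L.
\end{equation}

\begin{lemma}\label{four}
Let $q$ be an odd positive multiple of $\rho$, and let $M$ be a good integer with $4\Theta^2M<\kappa Kq^2$. Then there exist $\alpha\in\cA$ and $x_1,\ldots,x_4\in\NN$, with $x_3+x_4=q$ and $\sigma_\alpha\mid(x_3,x_4)$, such that
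\[
x_1^3+x_2^3+\sigma_\alpha x_3^3+\sigma_\alpha x_4^3=\tfrac14Kq^3+3q\Theta^2M.
\]
\end{lemma}

\begin{proof}
Take $\alpha$ and a rational solution $(y_0,z_0)$ from Lemma \ref{rational}, and write $\sigma=\sigma_\alpha$ and $D=D_\alpha$. The element $\xi=\alpha y_0+z_0\sqrt D$ has norm $\alpha M$. Let $\fa$ be the ramified prime above $\alpha$. By selecting one prime above each $p\mid M$, form an integral ideal $\fm$ of norm $M$ that is coprime to its conjugate. The fractional ideal $\xi\fa^{-1}\fm^{-1}$ has norm $1$, and so equals $\fb\overline\fb^{\,-1}$ for some fractional ideal $\fb$. Lemma \ref{multiplier} supplies an integral ideal $\fc$ in the class of $\fb$ with $\Nm\fc\mid Q$. Since $\overline\fb^{\,-1}$ also lies in this class, the integral ideal
\[
(\Theta/\Nm\fc)\,\fa\fm\fc^2
\]
is principal, and its norm is $\alpha\Theta^2M$. Let $\zeta=\frac12(y'+z\sqrt D)$ be a generator, where $y'\equiv z\pmod2$. Then $y'^2+\alpha\sigma z^2=4\alpha\Theta^2M$, so that $y'=\alpha y$ for an integer $y$ with
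\begin{equation}\label{2.7}
\alpha y^2+\sigma z^2=4\Theta^2M.
\end{equation}

Since $\rho\mid\zeta$, we have $\rho\mid z$. Since $M$ is even and $\alpha\Theta$ is odd, exactly one of the two primes above $2$ divides $\zeta$. If $y$ and $z$ were even, then $\zeta=a+b\sqrt D$ with $a,b\in\ZZ$. Its norm being even, we would have $a\equiv b\pmod2$, and hence $2\mid\zeta$. Thus $y$ and $z$ are odd.

By \eqref{2.4}, \eqref{2.7} and the bound assumed on $M$, one has $|y|<q\alpha$ and $|z|<q$. The numbers \eqref{2.1} are therefore positive integers. Moreover $x_3$ and $x_4$ are divisible by the odd number $\rho$, and hence by $\sigma$. The lemma now follows from \eqref{2.2} and \eqref{2.7}.
\end{proof}

\section{The fifth summand: roots of a cubic congruence}
In view of Lemma \ref{four}, we seek natural numbers $q$ and $w$ for which the number $M=M(q,w)$ defined by
\begin{equation}\label{3.1}
n-cw^3-\tfrac14Kq^3=3q\Theta^2M
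\end{equation}
is a good integer. The modulus $q\Theta^2$ exceeds the range available to $w$, so we need the congruence $cw^3\equiv n\pmod q$ to have many roots. The coefficient $c$ is there to guarantee this.

Put $t=\lfloor L/(1000\log L)\rfloor$ and $T=3^t$. By the Chebotarev density theorem for the splitting field of $x^3-5$, there are $\gg L^5/\log L$ primes $p\in(L^5,2L^5]$ such that $p\equiv1\pmod3$, $p\nmid n$, and $5$ is not a cube modulo $p$. For each of them, one choice of $c\in\{1,5^4,5^5\}$ gives the congruence $cw^3\equiv n\pmod p$ three roots. Fix a value of $c$ that serves for at least $t$ of these primes, and let $R$ be the product of $t$ of them. Then
\[
R\le L^{6t}\le n^{3/500}\quad\text{and}\quad(R,30\Theta n)=1.
\]
Since $\log T\asymp L/\log L$, it follows from \eqref{2.6} that $\Theta$, $K$, $H$ and $L$ are all $T^{o(1)}$.

We next describe the moduli $q$. They have a prime factor at each of a sequence of scales, a feature needed only in \S4. Put
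\[
Z=T^{1/(20s)},\quad P_1=Z^{1/20}\quad\text{and}\quad P_{i+1}=P_i^2,
\]
and let $I$ be the largest index with $P_I\le n^{1/100}$. Then
\begin{equation}\label{3.2}
\log P_1\ge\frac{L}{10^6s\log L},\quad I\ll\log\log L,\quad P_I>n^{1/200},\quad P_1\cdots P_I\le n^{1/50}.
\end{equation}
Let $\cQ$ be the set of integers $q=\Theta R\varpi p_1\cdots p_I$ for which $\varpi,p_1,\ldots,p_I$ are primes congruent to $2$ modulo $3$ and not dividing $n$, with $P_i<p_i\le2P_i$, and
\begin{equation}\label{3.3}
\tfrac14(1+\kappa)Kq^3\le n\le\tfrac14(1+3\kappa)Kq^3.
\end{equation}
Write $X=(n/K)^{1/3}$, so that $X<q<2X$. When $p_1,\ldots,p_I$ are fixed, the condition \eqref{3.3} confines $\varpi$ to a subinterval of $(Y,2Y)$ of length $\gg Y$, where
\begin{equation}\label{3.4}
Y=X(\Theta Rp_1\cdots p_I)^{-1}>n^{3/10}.
\end{equation}
There are therefore $\gg Y/L$ choices for $\varpi$. The primes $\varpi,p_1,\ldots,p_I$ lie in disjoint ranges, so they are determined by $q$. For each $i$, the sum of $1/p_i$ over the permitted primes is at least $1/L$. Consequently,
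\begin{equation}\label{3.5}
|\cQ|\gg X(\Theta R)^{-1}L^{-I-1}=XR^{-1}T^{o(1)}.
\end{equation}

Fix an even integer $\mu$ coprime to $\Theta$, with $\leg{\mu}{\ell}=\vartheta$ for all $\ell\in\cS$. For $q\in\cQ$, let $\cW(q)$ be the set of integers $w$ with
\[
0<w\le W=\Bigl(\frac{\kappa n}{2c}\Bigr)^{1/3}
\]
that satisfy
\begin{equation}\label{3.6}
cw^3\equiv n-\tfrac14Kq^3-3q\Theta^2\mu\pmod{6\Theta^3q}.
\end{equation}
For such $w$, the number $M(q,w)$ is an integer congruent to $\mu$ modulo $2\Theta$. Thus it is even, is coprime to $\Theta$, and satisfies condition (a) of \S2. By \eqref{3.3} and the choice of $W$, we also have
\begin{equation}\label{3.7}
0<4\Theta^2M(q,w)<\kappa Kq^2.
\end{equation}

The modulus in \eqref{3.6} is the product of the coprime integers $R$ and $m_q=6\Theta^3q/R$. Modulo $R$, the congruence reads $cw^3\equiv n$ and has $T$ solutions. Modulo $m_q$ it has exactly one solution. Indeed, cubing permutes the residues modulo $6$, while every prime dividing $m_q/6$ divides $q$, is congruent to $2$ modulo $3$, and is coprime to $2cn$. The expected size of $\cW(q)$ is thus
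\[
V_q=\frac{TW}{6\Theta^3q}=T^{1+o(1)}.
\]
We write $U=\sum_{q\in\cQ}V_q$, and note from \eqref{3.5} that
\begin{equation}\label{3.8}
U=|\cQ|T^{1+o(1)}\ge XR^{-1}T^{1+o(1)}.
\end{equation}

When $r\mid R$ and $(a,r)=1$, define
\[
\Delta_r(a)=\sup_{\mathcal I}\Bigl|\#\{\tau\in\mathcal I\cap\ZZ:c(a\tau)^3\equiv n\ (\mathrm{mod}\ r)\}-3^{\omega(r)}|\mathcal I|/r\Bigr|,
\]
the supremum being over bounded real intervals. This depends only on $a$ modulo $r$. If $(m,r)=1$, then every residue class modulo $m$ has a representative $b$ divisible by $r$. On writing $w=b+m\tau$, we see that for every such class,
\begin{equation}\label{3.9}
\Bigl|\#\{0<w\le W:w\equiv b\ (\mathrm{mod}\ m),\ cw^3\equiv n\ (\mathrm{mod}\ r)\}-\frac{3^{\omega(r)}W}{mr}\Bigr|\le\Delta_r(m).
\end{equation}
We bound this error on average by the argument with which Hooley \cite{Hoo} proved the equidistribution of roots of polynomial congruences. As Kowalski and Soundararajan \cite{KS} have shown, that argument depends only on the Chinese Remainder Theorem, and for this reason it is uniform in $n$.

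\begin{lemma}\label{equi}
Whenever $r\mid R$ and $(d,r)=1$, one has
\[
\sum_{q\in\cQ}\Delta_r(dm_q)\le UT^{-1/3+o(1)}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ run over the roots of $c\nu^3\equiv n\pmod r$, which number at most $T$, and put $S(a)=\sum_\nu e^{2\pi ia\nu/r}$. With $\overline a$ the inverse of $a$ modulo $r$, the quantity $\Delta_r(a)$ is the unnormalised discrepancy of the points $\overline a\nu/r$ modulo $1$. The Erd\H os--Tur\'an inequality \cite[Corollary 1.1]{Mon} therefore gives
\[
\Delta_r(a)\ll T^{2/3}+\sum_{1\le h\le T^{1/3}}h^{-1}|S(h\overline a)|.
\]
If $h(\nu-\nu')\equiv0\pmod r$, then $\nu$ and $\nu'$ agree modulo each prime factor of $r$ not dividing $h$. Given $\nu$, this leaves at most $3^{\omega((h,r))}\le h$ choices for $\nu'$. By orthogonality, $\sum_{a\bmod r}|S(ha)|^2\le rTh$. Cauchy's inequality now shows that
\[
\sum_{\substack{a\bmod r\\(a,r)=1}}\Delta_r(a)\ll rT^{2/3}+rT^{1/2}\sum_{1\le h\le T^{1/3}}h^{-1/2}\ll rT^{2/3}.
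\]

Fix $p_1,\ldots,p_I$. Then $dm_q$ is the product of $\varpi$ and a fixed integer coprime to $r$. We extend the sum over $\varpi$ to all integers in $(Y,2Y)$ coprime to $r$. Since $Y>r$ by \eqref{3.4}, this sum is $O(YT^{2/3})$. There are $\gg Y/L$ choices of $\varpi$, so on summing over $p_1,\ldots,p_I$ we obtain the bound $O(|\cQ|LT^{2/3})$. The lemma follows from \eqref{3.8}.
\end{proof}

Let $\cM$ be the set of pairs $(q,w)$, with $q\in\cQ$ and $w\in\cW(q)$, such that each prime $p>5$ dividing $M(q,w)$ either is one of the factors $\varpi,p_1,\ldots,p_I$ of $q$, or satisfies $p>Z$ and $p\nmid nq$.

\begin{lemma}\label{sifted}
One has $|\cM|\gg UL^{-3}$. Moreover, when $(q,w)\in\cM$, the integer $M(q,w)$ satisfies conditions \textup{(a)} and \textup{(b)} of \S2.
\end{lemma}

\begin{proof}
Let $q\in\cQ$, and let $d$ be squarefree with $(d,30q)=1$. Then $d\mid M(q,w)$ if and only if $cw^3\equiv n-\frac14Kq^3\pmod d$. The number $\varrho_q(d)$ of solutions of this congruence is multiplicative in $d$, with $\varrho_q(p)\le3$. By \eqref{3.9},
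\begin{equation}\label{3.10}
\bigl|\#\{w\in\cW(q):d\mid M(q,w)\}-\varrho_q(d)V_q/d\bigr|\le\varrho_q(d)\Delta_R(dm_q).
\end{equation}
Apply Lemma \ref{sieve}, with $\Pi$ the product of the primes in $[7,Z]$ not dividing $q$, and sum over $q$. The main terms total $\gg U(\log Z)^{-3}\gg UL^{-3}$. By Lemma \ref{equi}, the remainder terms total at most
\[
\sum_{\substack{d\le T^{1/20}\\(d,R)=1}}d\sum_{q\in\cQ}\Delta_R(dm_q)\le UT^{-1/5}.
\]
Thus there are $\gg UL^{-3}$ pairs $(q,w)$ for which every prime factor of $M(q,w)$ in $[7,Z]$ divides $q$.

Since $M(q,w)$ is coprime to $\Theta$, such a pair lies in $\cM$ unless $M(q,w)$ is divisible by a prime $p>Z$ with $p\mid n$, or by a prime $p\mid R$. There are at most $L$ primes of the first kind, and none divides $q$. By \eqref{3.10} and Lemma \ref{equi}, they account for at most
\[
3L\bigl(U/Z+UT^{-1/3+o(1)}\bigr)\ll UL^{-4}
\]
pairs. If $p\mid R$ and $p\mid M(q,w)$, then \eqref{3.1} gives $cw^3\equiv n\pmod{p^2}$. This places $w$ in one of three classes modulo $p^2m_q$. By \eqref{3.9} with $r=R/p$, the number of such $w\in\cW(q)$ is at most $V_q/p+3\Delta_{R/p}(p^2m_q)$. The primes dividing $R$ therefore account for at most
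\[
t\bigl(UL^{-5}+UT^{-1/3+o(1)}\bigr)\ll UL^{-4}
\]
pairs. This proves the first assertion.

We have already verified (a). When $(q,w)\in\cM$, every prime factor of $M^*$ exceeds $P_1$, and $P_1>2H$. Since $M\le n$, it follows from \eqref{3.2} that $\omega(M^*)\le10^6s\log L$. Condition (b) is now a consequence of \eqref{2.3}.
\end{proof}

\section{The removal of exceptional divisors}
It remains to secure condition (c). Lemma \ref{equi} saves only a power of $T$, whereas Lemma \ref{rare} permits the number of exceptional integers to be a small power of $n$. We therefore need a bound for the frequency with which $d\mid M(q,w)$ that saves a power of $d$, however large $d$ may be. We obtain one by varying a single prime factor of $q$, whose size is a small power of $d$. This leads to a congruence in a small box, which can be lifted to an equation in the manner of Cilleruelo, Garaev, Ostafe and Shparlinski \cite{CGOS}.

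\begin{lemma}\label{box}
Let $a\in\ZZ$, let $f\in\ZZ[\tau]$ be a cubic polynomial, and let $P\ge1$. Suppose that $d>(8P^3)^4$ is squarefree, and is coprime to $a$, to the leading coefficient of $f$, and to the discriminant of $f$. Then the congruence
\[
ak^3+f(\tau)\equiv0\pmod d
\]
has $O(P^{1/2})$ integral solutions with $0\le k,\tau\le P$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem on simultaneous approximation, there is an integer $\lambda$ with $1\le\lambda<d$ whose products with the four non-constant coefficients of $ak^3+f(\tau)$ all lie within $d^{3/4}$ of a multiple of $d$. Thus $\lambda(ak^3+f(\tau))$ is congruent modulo $d$ to a polynomial $G(k,\tau)=a'k^3+g(\tau)$, whose constant term has absolute value at most $d/2$, and whose other coefficients have absolute value at most $d^{3/4}$. On the box we have $|G|\le4d^{3/4}P^3+d/2<d$. Every solution of the congruence therefore satisfies $G(k,\tau)=0$.

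Since $d$ is squarefree, some prime divides $d$ but not $\lambda$. Reduction modulo this prime shows that $a'\ne0$, and that $g$ is a cubic with non-zero discriminant. By Eisenstein's criterion at a linear factor of $g$, the polynomial $G$ is irreducible over $\mathbb C$. The theorem of Bombieri and Pila \cite{BP} states that an absolutely irreducible plane cubic has $O_\varepsilon(P^{1/3+\varepsilon})$ integral points in a square of side $P$, uniformly in its coefficients. The lemma follows.
\end{proof}

\begin{lemma}\label{large}
Let $d>1$ be squarefree with $(d,30)=1$. Then there are at most $Ud^{-1/1000}$ pairs $(q,w)\in\cM$ with $d\mid M(q,w)$, and there are none unless $P_1<d\le n$.
\end{lemma}

\begin{proof}
We may suppose that there is at least one such pair. Then $d\le n$, and all prime factors of $d$ exceed $P_1$ and are coprime to $nR$. In particular, a quantity of size $T^{o(1)}$ is also $d^{o(1)}$. Since $d$ has $d^{o(1)}$ divisors, it suffices to show that for each factorisation $d=d_1d_2$, at most $Ud^{-1/800+o(1)}$ of the pairs have $(d,q)=d_1$.

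Suppose first that $d_1\ge d^{1/2}$. At most $2X/(Rd_1)$ elements of $\cQ$ are divisible by $d_1$, and for each of them $|\cW(q)|\le V_q+T=T^{1+o(1)}$. By \eqref{3.8}, the number of pairs is at most $Ud^{-1/2+o(1)}$.

Suppose next that $d_2>d^{1/2}$, and that some pair has $(d,q)=d_1$. Then $d_2$ is coprime to $q$, so that by the definition of $\cM$ its prime factors exceed $Z=P_1^{20}$. Let $i\le I$ be the largest index with $P_i^{20}\le d_2$. If $i<I$, then $P_i^{40}>d_2>d^{1/2}$. If $i=I$, then $P_i>n^{1/200}$. In either case,
\begin{equation}\label{4.1}
P_i\ge d^{1/200}.
\end{equation}

For each pair under consideration, write $q=q_0k$ with $k=p_i$, and $w=w_0+q_0\tau$ with $0\le w_0<q_0$. The integer $q_0$ is a multiple of $R$ not exceeding $2X/P_i$, so it takes at most $2X/(RP_i)$ values. Given $q_0$, the congruence $cw_0^3\equiv n\pmod{q_0}$ leaves $T$ possibilities for $w_0$. Also,
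\[
k\le2P_i\quad\text{and}\quad0\le\tau\le W/q_0\le2K^{1/3}P_i,
\]
so that both $k$ and $\tau$ are at most $P=P_i^{3/2}$. By \eqref{3.1}, we have
\[
\tfrac14Kq_0^3k^3+c(w_0+q_0\tau)^3-n\equiv0\pmod{d_2}.
\]
The cubic polynomial $c(w_0+q_0\tau)^3-n$ has leading coefficient $cq_0^3$ and discriminant $-27c^2n^2q_0^6$. Since $Z>K$, the modulus $d_2$ is coprime to $3cKnq_0$. Moreover $d_2\ge P_i^{20}>(8P^3)^4$. Lemma \ref{box} shows that for given $q_0$ and $w_0$ there are $O(P_i^{3/4})$ choices of $(k,\tau)$. By \eqref{3.8} and \eqref{4.1}, the number of pairs is therefore
\[
\ll\frac{X}{RP_i}\cdot T\cdot P_i^{3/4}\le UT^{o(1)}P_i^{-1/4}\le Ud^{-1/800+o(1)},
\]
as required.
\end{proof}

We can now prove Theorem \ref{t2}. By \eqref{3.2}, one has $P_1>\exp(L^{1-\delta/2})$. Cover $(P_1,n]$ by the intervals $(Y/2,Y]$ with $Y=2^{-j}n>P_1$ and $j\ge0$. Lemmata \ref{rare} and \ref{large} show that the number of pairs $(q,w)\in\cM$ for which $M(q,w)$ has an exceptional divisor is
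\[
\ll U\sum_YY^{9\eta-1/1000}\ll UP_1^{-1/10000}=o(UL^{-3}).
\]
By Lemma \ref{sifted}, it follows that $M(q,w)$ is good for $\gg UL^{-3}$ pairs $(q,w)$.

For each such pair, the integer $q$ is an odd multiple of $\rho$, and \eqref{3.7} holds. Lemma \ref{four} and \eqref{3.1} then give
\[
n=x_1^3+x_2^3+\sigma_\alpha x_3^3+\sigma_\alpha x_4^3+cw^3
\]
in natural numbers, with $\sigma_\alpha\mid(x_3,x_4)$ and $\sigma_\alpha\le2^uH^3\le L^{2u}$. Since $x_3+x_4=q$, distinct pairs yield distinct solutions of \eqref{1.1}. Finally, \eqref{3.8} shows that $UL^{-3}\ge n^{1/3-3/500-o(1)}$, and $\frac13-\frac3{500}>\frac8{25}$. This proves Theorem \ref{t2} with $A=2u$. Each of the five summands is cube-full, and so Theorem \ref{t1} follows.

The fifth summand was spent on making $n-cw^3$ divisible by a modulus of size nearly $n^{1/3}$. With four summands there would be no variable left for this purpose, and the question of Erd\H os and Ivi\'c for $r=3$ appears to require a further idea.

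\end{document}
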